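\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\vp}{\varphi}
\newcommand{\ev}[1]{\langle #1\rangle}
\newcommand{\nr}[1]{\|#1\|}
\newcommand{\one}{\mathbf{1}}
\newcommand{\IF}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\zz}{\mathsf{z}}
\newcommand{\tr}{\mathsf{t}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
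\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\title[Particles in the symmetric phase of $\vp^4_2$ and $\vp^4_3$]{Isolated particles in the whole symmetric phase\\ of the $\vp^4_2$ and $\vp^4_3$ quantum fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the continuum $\vp^4$ theory in two and three space-time dimensions has an isolated one-particle shell for all values of the coupling constant and of the mass parameter at which the susceptibility is finite. This was known at weak coupling. The proof adapts the memory percolation of Ott and Velenik~\cite{OV} to the random walk representation of the field. It yields a renewal structure whose estimates are uniform in the lattice spacing.
\end{abstract}

\maketitle

\section{Introduction and results}

In 1974, Glimm, Jaffe and Spencer~\cite{GJS} showed that the weakly coupled $P(\vp)_2$ quantum fields describe particles: above the vacuum, the energy-momentum spectrum starts with a mass shell, and a second gap, the \emph{upper gap}, separates this shell from the rest of the spectrum. This is the standard hypothesis of the Haag--Ruelle scattering theory. Burnap~\cite{Burnap} later obtained it for the weakly coupled $\vp^4_3$ field. Both proofs rest on cluster expansions. For $\vp^4$ interactions, correlation inequalities give some information up to the critical point: the even sector has no spectrum between the vacuum and twice the mass~\cite{Feldman,Spencer}, and the two-point spectral measure has an atom for almost every value of the mass (see~\cite{GJ74} and~\cite[Chapter~17]{GJ}). They do not exclude further spectrum accumulating at this atom. More recently, a log-Sobolev inequality was proved in the whole symmetric phase~\cite{BD}. As far as we know, the upper gap in this phase has remained open beyond weak coupling.

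In statistical mechanics, the upper gap is the separation of masses of the Ornstein--Zernike theory. For lattice models, it has been established without small parameter: see~\cite{CIV} for the Ising model above its critical temperature, and~\cite{AK,FH} for recent work on supercritical percolation. Ott and Velenik~\cite{OV}, building on~\cite{CFF}, added a decisive ingredient. They encode the dependence between the successive pieces of a long cluster by a percolation of sticks, and obtain an exact renewal at each point that no stick covers. These works use finite energy at the scale of the lattice, so that their constants degenerate in a continuum limit. Estimates that are uniform near criticality were obtained in~\cite{DM} for planar random-cluster models, by methods that rely on planarity.

We show here that the idea of~\cite{OV} survives the continuum limit of the $\vp^4$ model in dimensions $2$ and $3$, and that it gives the upper gap at every coupling in the symmetric phase.

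\subsection{Particle structure of the continuum theory}

Throughout, $d\in\{2,3\}$. Given $g>0$, $\nu\in\R$ and a finite $\Lambda\subset\Zd$, let $\ev{\cdot}_\Lambda$ be the expectation for the probability measure on $\R^\Lambda$ with density proportional to
\[
\exp\Bigl(-\frac12\sum_{\{x,y\}}(\vp_x-\vp_y)^2-\sum_{x}\Bigl(\frac g4\vp_x^4+\frac\nu2\vp_x^2\Bigr)\Bigr).
\]
The first sum is over the edges of $\Zd$, and $\vp=0$ outside $\Lambda$. Correlations increase with $\Lambda$ and define an infinite-volume state $\ev{\cdot}$. We set
\[
G(x)=\ev{\vp_0\vp_x},\qquad \chi=\sum_{x\in\Zd}G(x).
\]

Fix a coupling constant $\lambda>0$. For a sequence of lattice spacings $a\downarrow0$, let $g=\lambda a^{4-d}$ and let $\nu=\nu_a$ be such that
\begin{equation}\label{eq:phase}
0<\liminf_{a\downarrow0}a^2\chi\leq\limsup_{a\downarrow0}a^2\chi<\infty .
\end{equation}

\begin{remark}
Condition~\eqref{eq:phase} describes the whole symmetric phase. Indeed, let $\nu_a$ be the sum of the usual counterterm and of $a^2r$, where $r\in\R$ is the mass parameter. Then~\eqref{eq:phase} holds for large $r$~\cite{BFSo}. Since $1/\chi$ is nondecreasing and $1$-Lipschitz in $\nu$~\cite{GJ74}, it holds exactly on a half-line $r>r_{\rm c}(\lambda)$, and $\limsup a^2\chi\geq1/(r-r_{\rm c})$ there. This is the phase considered in~\cite{BD}.
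\end{remark}

For $f\in C_c^\infty(\R^d)$, let $\Phi_a(f)=a^{(d+2)/2}\sum_xf(ax)\vp_x$. Under~\eqref{eq:phase}, the moments of these variables are bounded, and we call \emph{continuum limit} any field $\Phi$ whose moments are their limits along a subsequence. It is translation invariant and reflection positive. Let $\vartheta$ be the reflection through $\{x_1=0\}$ and $\tr_z$ the translation by $z$. The Osterwalder--Schrader construction~\cite{OS,GJ} turns the polynomials in the $\Phi(f)$, with $f$ supported in $\{x_1>0\}$, into a dense subspace of a Hilbert space $\HH$, with vacuum $\Omega=1$. The Hamiltonian $H\geq0$ and the momentum $P$ are defined by
\[
\ev{\overline{\vartheta F}\;\tr_{(r,y)}F'}=(F,e^{-rH+iy\cdot P}F'),\qquad r\geq0,\ y\in\R^{d-1}.
\]

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$ and $\lambda>0$, and consider any continuum limit satisfying~\eqref{eq:phase}. There exist $M,\delta>0$, an open neighborhood $U$ of $0$ in $\R^{d-1}$ and a real-analytic function $\EE:U\to[M,(1+\delta)M)$, with $\EE(0)=M$, for which the following holds.
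\begin{enumerate}[label=(\roman*)]
\item $H\geq M$ on the orthogonal complement of $\Omega$.
\item Let $\HH_1$ be the spectral subspace of $H$ for the interval $(0,(1+\delta)M)$. There is a unitary map from $\HH_1$ onto $L^2(U,\dd k)$ which turns $P$ and $H$ into multiplication by $k$ and by $\EE(k)$.
\item The projections of the vectors $\Phi(f)$ span a dense subspace of $\HH_1$.
\end{enumerate}
Moreover, $\delta$ depends only on an upper bound on $\lambda(a^2\chi)^{(4-d)/2}$.
\end{theorem}

Thus, the only excitation with energy below $(1+\delta)M$ is a single particle, and the field creates it. The theorem does not use rotation invariance. When the latter is available, it takes the familiar relativistic form.

\begin{corollary}\label{cor:main}
If the continuum limit is Euclidean invariant, then the spectrum of the mass operator $(H^2-P^2)^{1/2}$ is contained in
\[
\{0\}\cup\{M\}\cup[(1+\delta)M,\infty),
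\]
and the shell of mass $M$ is present, with multiplicity one. When $d=2$ and the counterterm is given by Wick ordering, the limit is the usual Euclidean invariant $\vp^4_2$ field of~\cite{GRS}, so that this conclusion holds for all $\lambda>0$ and all $r>r_{\rm c}(\lambda)$.
\end{corollary}

We do not address the rotation invariance of the lattice limit in dimension $3$.

\subsection{A uniform upper gap on the lattice}

Theorem~\ref{thm:main} follows from a statement at fixed lattice spacing. Assume that $\chi<\infty$ and set
\[
\chi_t=\sum_xe^{tx_1}G(x),\qquad m=\sup\{t\geq0:\chi_t<\infty\}.
\]
Consider the linear span of the odd functions $\vp_{z_0}\cdots\vp_{z_{2n}}\exp(-\frac12\sum_xh_x\vp_x^2)$, with $h\geq0$, that depend on finitely many spins in $\{x_1\geq0\}$. For $k\in[-\pi,\pi]^{d-1}$, the form
\begin{equation}\label{eq:fiber}
(F,F')_k=\sum_{y\in\Z^{d-1}}e^{-ik\cdot y}\ev{\overline{\vartheta F}\;\tr_{(0,y)}F'}
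\end{equation}
is nonnegative on this space. It defines the Hilbert space $\HH_k$ of odd states with momentum $k$, on which $\tr_{e_1}$ acts as a nonnegative contraction $e^{-H}$ (see Appendix~\ref{app}). We write $|\cdot|$ for the supremum norm.

\begin{theorem}\label{thm:lattice}
For any $A>0$, there exist $\chi_0,c>0$ and $0<\delta<\kappa<1$ such that the following holds whenever
\begin{equation}\label{eq:hyp}
\chi_0\leq\chi<\infty\qquad\text{and}\qquad g\chi^{(4-d)/2}\leq A .
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item $c\leq m\sqrt\chi\leq2$.
\item If $|k|\leq\kappa m$, the spectrum of $H$ on $\HH_k$ in $[0,(1+\kappa)m)$ consists of one simple eigenvalue $E(k)\in[m,(1+\kappa/2)m]$. The projection of $\vp_0$ on the eigenspace has squared norm at least $c\sqrt\chi$. Moreover, $E(0)=m$, and $E$ extends analytically to the complex polydisc $\{|k|<2\kappa m\}$, where $|E|\leq2m$.
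\item If $\kappa m\leq|k|\leq\delta$, then $H\geq(1+\delta)m$ on $\HH_k$.
\end{enumerate}
\end{theorem}

\subsection{Open problems}

Several questions are left open by these results.
\begin{itemize}
\item Our $\delta$ is small. One expects no mass spectrum in $(M,2M)$, and none in $(M,3M)$ in the odd sector.
\item Our $\delta$ deteriorates as $A\to\infty$. A bound uniform in $A$ would apply to the massive scaling limits of the three-dimensional Ising model.
\item In the broken phase of $\vp^4_3$, truncated correlations are not sums over a single walk, and the method does not apply as it stands.
\end{itemize}

\section{Random walk representation, notations and strategy of the proof}

The classical facts that we use are stated in Appendix~\ref{app}.

\subsection{Random walk representation of the $\vp^4$ model}

Assume that $\chi<\infty$. Write $f\cdot f'=\sum_xf_xf'_x$. The letter $h$ always denotes a finitely supported nonnegative function on $\Zd$, and $\ev{\cdot}^h$ is the state $\ev{\cdot}$ tilted by $e^{-h\cdot\vp^2/2}$.

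A \emph{path} is a right-continuous, piecewise constant function $\omega=(X_s)_{0\leq s\leq T}$ with values in $\Zd$. Its local time is $\ell_\omega(x)=\int_0^T\IF{X_s=x}\dd s$. Let $\Q_x$ be the measure under which $T$ is distributed according to Lebesgue measure on $(0,\infty)$ and $X$ is the simple random walk from $x$, jumping to each neighbor at rate $1$. Let $\Q_{x,y}$ be its restriction to $\{X_T=y\}$. Define
\[
w^h(\ell)=e^{-g\ell\cdot\ell-(\nu+h)\cdot\ell}\,\ev{e^{-g\ell\cdot\vp^2}}^h,\qquad w^h(\omega)=w^h(\ell_\omega),\qquad w=w^0 .
\]
It follows from the definition that
\begin{equation}\label{eq:chain}
w^h(\ell+\ell')=w^h(\ell)\,w^{h+2g\ell}(\ell')\qquad\text{and}\qquad w^h(\omega)\leq e^{-\nu T}.
\end{equation}
The representation of Symanzik, Brydges--Fr\"ohlich--Spencer and Dynkin~\cite{BFSp,Dynkin,FFS} reads
\begin{equation}\label{eq:BFS}
\ev{\vp_{z_1}\cdots\vp_{z_{2n}}}^h=\sum_{\text{pairings}}\int\prod_{\text{pairs }\{i,j\}}\Q_{z_i,z_j}(\dd\omega_{ij})\;w^h\Bigl(\sum\ell_{\omega_{ij}}\Bigr).
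\end{equation}
By~\eqref{eq:chain} and Griffiths' inequality, an unconstrained path from $x$ to $y$ can be integrated out, in the presence of any other paths, at the cost of a factor at most $G(y-x)$. In particular, \eqref{eq:BFS} is at most $\sum\prod G(z_i-z_j)$, which is the Gaussian inequality. Integrating out a loop from $z$ to $z$ first gives Lebowitz' inequality
\begin{equation}\label{eq:Leb}
0\leq\ev{\vp_x\vp_y;\vp_z^2}^h\leq2G(x-z)G(z-y).
\end{equation}

The next lemma writes the weight as the product of a contact repulsion and of an attractive memory.

\begin{lemma}\label{lem:memory}
For any path $\omega$,
\[
w(\omega)=\exp\Bigl(-g\ell_\omega\cdot\ell_\omega-(\nu+gG(0))T+\iint_{0<s<u<T}J(s,u)\,\dd s\,\dd u\Bigr),
\]
where $J(s,u)$ is a translation invariant function of the restriction $\omega[s,u]$, and
\begin{equation}\label{eq:J}
0\leq J(s,u)\leq2g^2G(X_u-X_s)^2 .
\end{equation}
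\end{lemma}

\begin{proof}
Let $\ell_{s,u}$ be the local time of $\omega[s,u]$. The derivative in $u$ of $\log\ev{e^{-g\ell_{s,u}\cdot\vp^2}}$ is $-g\ev{\vp_{X_u}^2}^{2g\ell_{s,u}}$. This equals $-gG(0)$ at $s=u$, and its derivative in $s$ is $-J(s,u)$, with
\[
J(s,u)=g^2\ev{\vp_{X_s}^2;\vp_{X_u}^2}^{2g\ell_{s,u}}.
\]
Integrate twice and use~\eqref{eq:Leb}.
\end{proof}

\subsection{Notations}

From now on, we assume~\eqref{eq:hyp}, with $\chi_0\geq1$, and we set $L=\sqrt\chi$. Thus $g\leq AL^{d-4}$. Lengths will be of order $L$ and times of order $L^2$. Unless stated otherwise, $c,C$ are positive constants that depend only on $A$.

For a path $\omega$, let $Y_s$ be the first coordinate of $X_s$, and let
\[
\Delta=X_T-X_0,\qquad\Delta_1=Y_T-Y_0,\qquad R=\max_s|X_s-X_0| .
\]
For nonnegative translation invariant functionals $f,f'$ of a path, define
\begin{gather*}
\nr f=\sup_h\int\Q_0(\dd\omega)\,w^h(\omega)f(\omega),\qquad\nr f_t=\nr{fe^{t\Delta_1}},\\
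(f*f')(\omega)=\int_0^Tf(\omega[0,s])\,f'(\omega[s,T])\,\dd s .
\end{gather*}
When $\nu$ is replaced by $s\geq\nu$, we write $G_s$, $\chi(s)$, $\chi_t(s)$ and $m(s)$.

\begin{lemma}\label{lem:norm}
We have $\nr{f*f'}_t\leq\nr f_t\nr{f'}_t$. For $\mu\geq0$ and $\psi\geq0$, we have $\nr{e^{-\mu T}\psi(\Delta)}\leq\sum_xG_{\nu+\mu}(x)\psi(x)$.
\end{lemma}

\begin{proof}
By the Markov property, cutting a path at a Lebesgue distributed time turns $\Q$ into the product of two copies of $\Q$. The first claim then follows from~\eqref{eq:chain}. Next, $\log\ev{e^{-g\ell\cdot\vp^2}}^h=-g\int_0^1\ev{\ell\cdot\vp^2}^{h+2gs\ell}\dd s$ is nondecreasing in $\nu$. So $e^{-\mu T}w^h$ is at most the weight $w^h$ of the model with parameter $\nu+\mu$, and we conclude by~\eqref{eq:BFS} and Griffiths' inequality.
\end{proof}

For instance, since $1^{*(j+1)}=T^j/j!$,
\begin{equation}\label{eq:time}
\nr T_t\leq\chi_t^2\qquad\text{and}\qquad\nr{e^{T/(2L^2)}}\leq2L^2 .
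\end{equation}

\subsection{Outline of the paper}

Section~\ref{sec:basic} contains the only ultraviolet estimates that we need. They come from differential inequalities in the style of~\cite{GJ74,AG}, and the counterterms never appear.

The renewal structure is built in Section~\ref{sec:renewal}. As in~\cite[Appendix~C]{OV}, the memory is represented by random sticks. By Lemma~\ref{lem:memory}, these can be taken to form a Poisson process, as was done for the polaron in~\cite{MV}. The repulsion needs a different treatment, because the past and the future of a Brownian path overlap at all small scales. We separate them by a short bridge, integrate over the bridge, and toss a coin that compensates its interaction with the rest of the path. This is a version of the splitting technique for Markov chains~\cite{AN}.

In Section~\ref{sec:CG}, we prove that renewals are frequent. The coarse-graining follows the general scheme of~\cite{CIV}, with moment bounds in place of finite energy. Theorem~\ref{thm:lattice} is proved in Section~\ref{sec:spec}, and the continuum statements in Section~\ref{sec:cont}.

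\section{Basic properties and estimates}\label{sec:basic}

Let $\ee(t)=2(\cosh t-1)$ and $B=\sum_xG(x)^2$. Since $\sum_{r\in\Z}e^{tr-E|r|}=2\sinh E/(\ee(E)-\ee(t))$, the spectral representation~\eqref{eq:spectral} gives, for any value of $\nu$ with $\chi<\infty$,
\begin{equation}\label{eq:chit}
\chi_t\leq\frac{\chi}{1-\ee(t)/\ee(m)}\leq\frac{\chi}{1-t/m},\qquad0\leq t<m .
\end{equation}
The infrared bound and Parseval's identity give
\begin{equation}\label{eq:bubble}
B\leq C\int_{\R^d}\min(\chi,|\xi|^{-2})^2\,\dd\xi\leq C\chi^{(4-d)/2}.
\end{equation}
In particular, $gB\leq C$. This is where the assumption $d<4$ is used.

\begin{lemma}\label{lem:basic}
Under~\eqref{eq:hyp}:
\begin{enumerate}[label=\alph*)]
\item $\nu\geq-C$, and $\chi(\nu+\mu)\leq C/\mu$ for all $\mu>0$;
\item $\chi(s)\,\ee(m(s))\geq c$ for all $s\geq\nu$, and $c/L\leq m\leq2/L$;
\item $G(x)\leq CL^{2-d}e^{-c|x|/L}$ whenever $|x|\geq L$.
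\end{enumerate}
\end{lemma}

\begin{proof}
a) Let $\uu(s)=1/\chi(s)$ and $\alpha=(4-d)/2$. We have $-\chi'=\frac12\sum_{y,z}\ev{\vp_0\vp_y;\vp_z^2}$, the differentiation being justified by~\eqref{eq:Leb}. Summing~\eqref{eq:AG} over $y$ and $z$ gives $-\chi'\geq\chi^2/(1+3gB)$. Hence, for $s\geq\nu$,
\begin{equation}\label{eq:uprime}
\uu'(s)\geq\bigl(1+Cg\,\uu(s)^{-\alpha}\bigr)^{-1}\geq c .
\end{equation}
So $\uu(\nu+\mu)\geq c\mu$. If $\nu<0$, this gives $c|\nu|\leq\uu(0)$. Comparing with $\Lambda=\{0\}$ and using $g\leq A$, we see that $\uu(0)\leq C$.

b) Apply Lemma~\ref{lem:norm}, in the model with parameter $s$, to the identity $1=\sum_{j\geq0}\mu^j(e^{-\mu T})^{*(j+1)}$. This yields
\begin{equation}\label{eq:GJ}
\chi_t(s)^{-1}\geq\chi_t(s+\mu)^{-1}-\mu .
\end{equation}
Let $\zz(s)=\chi(s)\ee(m(s))$. By~\eqref{eq:chit} and~\eqref{eq:GJ}, $\chi_t(s)$ is finite as soon as $\ee(t)<\zz(s+\mu)(\uu(s+\mu)-\mu)$. Take $\mu=\uu(s)/2$. Using~\eqref{eq:uprime},
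\[
\zz(s)\geq\zz(s+\mu)\,\frac{\uu(s+\mu)-\mu}{\uu(s)}\geq\zz(s+\mu)\exp\bigl(-Cg\,\uu(s)^{-\alpha}\bigr).
\]
Iterate this along $s_0=s$, $s_{j+1}=s_j+\uu(s_j)/2$. Since $\uu(s_{j+1})\geq(1+c)\uu(s_j)$, we have $s_j\to\infty$ and $\sum_jg\,\uu(s_j)^{-\alpha}\leq C$. Thus $\zz(s)\geq c\,\zz(s_j)$ for all $j$. When $s_j>0$, the bound $w\leq e^{-s_jT}$ shows that $\ee(m(s_j))\geq s_j$, while~\eqref{eq:GJ} gives $\uu(s_j)\leq\uu(\nu)+s_j-\nu$. So $\liminf_j\zz(s_j)\geq1$, and $\zz(s)\geq c$.

For the upper bound on $m$, evaluate the infrared bound at $\xi=\pi e_1$. With~\eqref{eq:spectral}, it gives $\chi\,\ee(m)/(\ee(m)+4)\leq1/4$. Hence $m^2\leq\ee(m)\leq4/(3\chi)$.

c) By~\eqref{eq:MMS}, $G(x)\leq G(y)$ for each of the points $y$ with $\nr y_1\leq|x|$ and $y_1\geq|x|/2$. There are at least $c|x|^d$ of them, so that $c|x|^dG(x)\leq\chi_{m/2}\,e^{-m|x|/4}\leq2L^2e^{-m|x|/4}$.
\end{proof}

Item~(i) of Theorem~\ref{thm:lattice} is now proved. We also need a maximal inequality, which we obtain by chaining.

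\begin{lemma}\label{lem:max}
For $0<\mu\leq1$, we have $\nr{e^{-\mu T+c\sqrt\mu R}}\leq C/\mu$.
\end{lemma}

\begin{proof}
Fix a constant $\mu_*\geq\max(1,-2\nu)$ and let $\Upsilon(\mu,r)=\mu\nr{e^{-\mu T}\IF{R>r}}$. If $\mu_*\leq\mu\leq4\mu_*$, then $w^he^{-\mu T}\leq e^{-\mu T/2}$. As $R>r$ requires more than $r$ jumps,
\[
\Upsilon(\mu,r)\leq2\Bigl(\frac{2d}{2d+\mu/2}\Bigr)^r\leq2e^{-c\sqrt\mu r}.
\]
If $\mu<\mu_*$, Lemmas~\ref{lem:norm} and~\ref{lem:basic}, \eqref{eq:chit} and the lattice symmetries give
\begin{equation}\label{eq:endpoint}
\nr{e^{-\mu T+c\sqrt\mu|\Delta|}}\leq C/\mu .
\end{equation}
Cut the path at the points of an independent Poisson process of rate $3\mu$. If $R>r$, then either the path is at distance larger than $r/4$ from $X_0$ at one of these points, or one of the pieces has $R>3r/4$. Set $f_0=e^{-\mu T}$, $f_1=e^{-\mu T}\IF{|\Delta|>r/4}$ and $f_2=e^{-4\mu T}\IF{R>3r/4}$. Averaging over the Poisson process,
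\[
e^{-\mu T}\IF{R>r}\leq3\mu f_1*f_0+f_2+3\mu(f_0*f_2+f_2*f_0)+9\mu^2f_0*f_2*f_0 .
\]
Therefore, $\Upsilon(\mu,r)\leq Ce^{-c\sqrt\mu r}+C\,\Upsilon(4\mu,3r/4)$. Iterating until the rate reaches $\mu_*$,
\[
\Upsilon(\mu,r)\leq\sum_{j\geq0}C^{j+1}e^{-c(3/2)^j\sqrt\mu r}\leq C'e^{-c\sqrt\mu r}\qquad\text{if }\sqrt\mu r\geq1 .
\]
For smaller $r$, we have $\Upsilon\leq C$ by~\eqref{eq:endpoint}. The lemma follows by integration in $r$.
\end{proof}

We now fix $\mu=\mu_0/L^2$, where the constant $\mu_0\geq1$ is so large that Lemma~\ref{lem:max} gives
\begin{equation}\label{eq:mu}
\nr{e^{-\mu T/2+6R/L}}\leq CL^2 ,
\end{equation}
and we take $\chi_0=\mu_0$.

\section{Renewal representation}\label{sec:renewal}

The construction depends on constants $1\leq K<K'$ and $N,\varepsilon_0>0$. They will be chosen in Section~\ref{sec:CG}, in terms of $A$ only. We write $W=KL$ and $W'=K'L$.

\subsection{Sticks, marks and cuts}

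Given a path $\omega$, we decorate it with two independent Poisson processes.
\begin{itemize}
\item The \emph{sticks} are intervals $(s,u)\subset(0,T)$, with intensity $J(s,u)\,\dd s\,\dd u$.
\item The \emph{marks} are points of $(0,T)$, with rate $\mu$. Each mark has an independent uniform \emph{color} in $\{1,2,3\}$ and an independent uniform \emph{label} in $[0,1]$.
\end{itemize}
Let $\MM$ be the measure on decorated paths obtained in this way from $w(\omega)\Q_0(\dd\omega)$. The restriction of a decorated path to a time interval keeps the marks and the sticks that lie in the interior of this interval.

A decorated path belongs to $\In$ if
\[
\min_sY_s\geq Y_0-W\quad\text{and}\quad g\int_0^TG(X_s-X_0)\IF{Y_s\leq Y_0+W'}\,\dd s\leq N .
\]
It belongs to $\Out$ if
\[
\max_sY_s\leq Y_T+W,\qquad g\int_0^TG(X_s-X_T)\IF{Y_s\geq Y_T-W'}\,\dd s\leq N,
\]
and it has a last mark $u$, which has color $1$ and satisfies $Y_T-Y_u>3W'$.

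For $x\in\Zd$ and a finitely supported $\ell\geq0$, define the weight of the bridges by
\[
b(x\,|\,\ell)=\int\Q_{0,x}(\dd\beta)\,w(\beta)\,e^{-\mu T}\,\IF{R\leq W'}\,e^{-2g\ell_\beta\cdot\ell},\qquad b(x)=b(x\,|\,0).
\]
It depends only on the restriction of $\ell$ to $\{|y|\leq W'\}$. The set of allowed displacements is
\[
D=\{x:\ x_1>3W,\ b(x)\geq\varepsilon_0L^{2-d}\}.
\]

\begin{lemma}\label{lem:bridge}
There exists $c_*=c_*(A,N,\varepsilon_0)>0$ with the following property. Let $x\in D$, let $\alpha\in\Out$ end at $0$ and let $\alpha'\in\In$ start at $x$. Then $\ell_\alpha\cdot\ell_{\alpha'}=0$, and
\[
\pi(\alpha,x,\alpha'):=\frac{c_*\,b(x)}{b(x\,|\,\ell_\alpha+\ell_{\alpha'})}\in[c_*,1].
\]
\end{lemma}

\begin{proof}
The path $\alpha$ lies in $\{y_1\leq W\}$ and $\alpha'$ lies in $\{y_1>2W\}$, so they are disjoint. Under the probability measure on bridges normalized by $b(x)$, the mean of $\ell_\beta(y)$ is at most
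\[
G(y)\,G(x-y)\,\IF{|y|\leq W'}/b(x).
\]
By Lemma~\ref{lem:basic}, $G(x-y)\leq CL^{2-d}$ on $\alpha$ and $G(y)\leq CL^{2-d}$ on $\alpha'$. By the definitions of $\Out$, $\In$ and $D$, the mean of $2g\ell_\beta\cdot(\ell_\alpha+\ell_{\alpha'})$ is thus at most $CN/\varepsilon_0$. Jensen's inequality gives the claim with $c_*=e^{-CN/\varepsilon_0}$.
\end{proof}

\begin{definition}
A \emph{cut} of a decorated path is a pair $\sigma<\tau$ of consecutive marks, with colors $2$ and $3$ respectively, such that
\begin{enumerate}[label=(C\arabic*)]
\item $\alpha=\omega[0,\sigma]\in\Out$ and $\alpha'=\omega[\tau,T]\in\In$;
\item $R(\omega[\sigma,\tau])\leq W'$ and $x=X_\tau-X_\sigma\in D$;
\item no stick contains $\sigma$ or $\tau$;
\item the label of $\sigma$ is at most $\pi(\alpha,x,\alpha')$, computed with the origin at $X_\sigma$.
\end{enumerate}
\end{definition}

\subsection{Factorization}

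\begin{lemma}\label{lem:factor}
Let $q(x)=c_*(\mu/3)^2\,b(x)\IF{x\in D}$. For nonnegative translation invariant functions $F,F'$ of a decorated path and any $\psi\geq0$,
\[
\MM\Bigl[\sum_{\text{cuts }(\sigma,\tau)}F(\omega[0,\sigma])\,\psi(X_\tau-X_\sigma)\,F'(\omega[\tau,T])\Bigr]=\MM[F;\Out]\;(q\cdot\psi)\;\MM[F';\In].
\]
\end{lemma}

\begin{proof}
Pairs of consecutive marks with colors $2,3$ have intensity $(\mu/3)^2e^{-\mu(\tau-\sigma)}\dd\sigma\,\dd\tau$. By the Mecke formula, the marks outside $[\sigma,\tau]$ keep their law. The integration over $\sigma$ and $\tau$ turns $\Q_0$ into a product measure on the three parts $\alpha,\beta,\alpha'$ of the path.

The probability of (C3) is $\exp(-\iint J)$, where the integral is over the intervals containing $\sigma$ or $\tau$. Assume (C1) and (C2). By Lemma~\ref{lem:memory} and $\ell_\alpha\cdot\ell_{\alpha'}=0$, the product of $w(\omega)$ and of this probability is
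\[
w(\alpha)\,w(\beta)\,w(\alpha')\,e^{-2g\ell_\beta\cdot(\ell_\alpha+\ell_{\alpha'})}.
\]
Given (C3), the sticks of $\alpha$ and $\alpha'$ are independent. They have the same law as if each part were alone, since $J(s,u)$ depends only on $\omega[s,u]$. Condition (C4) contributes a factor $\pi(\alpha,x,\alpha')$. Integrating over $\beta$ at fixed $x$, we are left with $\pi(\alpha,x,\alpha')\,b(x\,|\,\ell_\alpha+\ell_{\alpha'})=c_*b(x)$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $(\sigma,\tau)$ be a cut of $\omega$. The other cuts of $\omega$ are exactly those of $\omega[0,\sigma]$ and those of $\omega[\tau,T]$. Moreover, $\omega\in\In$ if and only if $\omega[0,\sigma]\in\In$.
\end{lemma}

\begin{proof}
Let $u$ be the mark preceding $\sigma$. By (C1) and (C2),
\begin{equation}\label{eq:sides}
Y_s\geq Y_\sigma-W'\ \text{ for }s\geq\sigma,\qquad Y_s\leq Y_\tau+W'\ \text{ for }s\leq\tau .
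\end{equation}
Because of the colors, any other cut $(\sigma',\tau')$, of $\omega$ or of one of the two parts, either has $\tau'<u$, or is preceded by a mark $u'>\tau$ of color $1$. Conditions (C2) and (C3) for $(\sigma',\tau')$ are the same in $\omega$ and in the relevant part, since no stick contains $\sigma$ or $\tau$. It remains to compare (C1) and (C4).

Let $s_0<u$ and suppose that $Y\geq Y_{s_0}-W$ on $[s_0,\sigma]$. Then $Y_\sigma>Y_u+3W'>Y_{s_0}+2W'$. By~\eqref{eq:sides}, $Y_s>Y_{s_0}+W'$ for all $s\geq\sigma$. It follows that $\omega[s_0,T]\in\In$ if and only if $\omega[s_0,\sigma]\in\In$. With $s_0=0$, this is the last claim. With $s_0=\tau'$, it settles (C1) for an earlier pair. It also shows that, after time $\sigma$, the path stays at distance larger than $W'$ from $X_{\sigma'}$, which settles (C4).

For a later pair, $Y_{\sigma'}>Y_{u'}+3W'>Y_\tau+2W'$. By~\eqref{eq:sides}, $Y_s<Y_{\sigma'}-W'$ for all $s\leq\tau$. So the path before $\tau$ plays no role in (C1) and (C4).
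\end{proof}

Let $I(x)=\MM[\Delta=x,\text{ no cut}]$. Define $I_{\rm in}$, $I_{\rm out}$ and $I_{\rm io}$ by adding the constraints $\In$, $\Out$ and $\In\cap\Out$, respectively. We also use $*$ for the convolution on $\Zd$, and we set $p=I_{\rm io}*q$. A decorated path has finitely many cuts. Applying Lemmas~\ref{lem:factor} and~\ref{lem:local} repeatedly at the first cut, we obtain the exact identity
\begin{equation}\label{eq:renewal}
G=I+\sum_{j\geq0}I_{\rm out}*q*p^{*j}*I_{\rm in}.
\end{equation}
Note that $p$ is supported in $\{x_1\geq L\}$. All these functions are invariant under $(x_1,y)\mapsto(x_1,-y)$.

\subsection{Boundary pieces}

To treat other states than $\vp_0$, we attach fixed pieces at the two ends of the walk. Let $\eta,\eta'$ be two paths, possibly empty, whose jumps are arbitrary. Write $\eta\omega\eta'$ for the path that runs through $X_0+\eta$, then $\omega$, then $X_T+\eta'$, and let
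\[
G^{\eta,\eta'}(x)=\int\Q_{0,x}(\dd\omega)\,w(\eta\omega\eta').
\]
We put sticks on the whole of $\eta\omega\eta'$, and marks on $\omega$ only. Cuts are defined as before. The preceding proofs did not use that $\alpha$ and $\alpha'$ have nearest-neighbor jumps. With displacements measured along $\omega$, they give
\begin{equation}\label{eq:renewal2}
G^{\eta,\eta'}=I^{\eta,\eta'}+\sum_{j\geq0}I_{\rm out}^{\eta,\varnothing}*q*p^{*j}*I_{\rm in}^{\varnothing,\eta'},
\end{equation}
with the same $p$ and $q$. By~\eqref{eq:chain},
\begin{equation}\label{eq:etabound}
w(\eta\omega\eta')\leq C_{\eta,\eta'}\,w(\omega).
\end{equation}

\section{Coarse-graining procedure and separation of masses}\label{sec:CG}

This section is devoted to the main estimate of the paper.

\begin{proposition}\label{prop:gap}
The constants $K,K',N,\varepsilon_0$ can be chosen, in terms of $A$ only, so that
\begin{equation}\label{eq:gap}
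\sum_xI(x)\,e^{mx_1+c|x|/L}\leq CL^2 .
\end{equation}
With the same $c$, the corresponding sum for $I^{\eta,\eta'}$ is finite for all $\eta,\eta'$.
\end{proposition}

We set
\[
v=\frac1{8L},\qquad\epsilon=\frac1{12000\,\mu_0},\qquad t=(1-\epsilon)m .
\]
Thus $c/L\leq t\leq2/L$, and $\chi_t\leq L^2/\epsilon$ by~\eqref{eq:chit}.

\subsection{Regular times}

A time $s\in[0,T]$ is \emph{regular} if
\[
Y_{s_2}-Y_{s_1}\geq v(s_2-s_1)-W\qquad\text{whenever }0\leq s_1\leq s\leq s_2\leq T .
\]
Let $T_{\rm irr}$ be the Lebesgue measure of the set of times that are not regular.

\begin{lemma}\label{lem:regular}
If $K$ is large enough, then $\nr{e^{T_{\rm irr}/(8L^2)}}_t\leq CL^2$.
\end{lemma}

\begin{proof}
The marks divide $[0,T]$ into \emph{pieces}. A \emph{segment} is a union of consecutive pieces. Call a segment a \emph{defect} if there are $s_1\leq s_2$, in its first and last piece respectively, with $Y_{s_2}-Y_{s_1}<v(s_2-s_1)-W$. Define a functional $f$ of a marked segment by $f=e^{T/(4L^2)}$ on defects, and $f=0$ otherwise.

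The defects cover the irregular times. Any finite family of intervals has a subfamily with disjoint interiors that covers at least half of its union. Hence
\begin{equation}\label{eq:families}
e^{T_{\rm irr}/(8L^2)}\leq\sum_{\mathcal F}\prod_{\gamma\in\mathcal F}f(\gamma),
\end{equation}
where the sum is over all families of segments with disjoint interiors, including the empty one.

For a defect, $\Delta_1\leq vT-W+R_{\rm first}+2R_{\rm last}$, where the last two terms refer to its first and last piece. Therefore
\[
fe^{t\Delta_1}\leq e^{-tW}\,e^{T/(2L^2)}\,e^{(2R_{\rm first}+4R_{\rm last})/L}.
\]
Let $\bar f$ be the average of $f$ over the marks inside the segment. Set $f_1=e^{-\mu T/2+6R/L}$ and $f_2=e^{T/(2L^2)}$. Separating the segments with one, two or more pieces,
\[
\bar fe^{t\Delta_1}\leq e^{-tW}\bigl(f_1+\mu f_1*f_1+\mu^2f_1*f_2*f_1\bigr).
\]
By~\eqref{eq:time} and~\eqref{eq:mu}, $\mu\nr{\bar f}_t\leq Ce^{-cK}$, with constants independent of $K$.

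A family of $j$ segments leaves $j+1$ gaps, each of which is empty or is a segment. By the Mecke formula and Lemma~\ref{lem:norm}, the $\nr\cdot_t$-norm of the average of the right-hand side of~\eqref{eq:families} is at most
\[
\mu^{-1}\sum_{j\geq0}(1+\mu\chi_t)^{j+1}\bigl(\mu\nr{\bar f}_t\bigr)^j .
\]
Since $\mu\chi_t\leq\mu_0/\epsilon$, this is at most $CL^2$ when $K$ is large.
\end{proof}

We fix such a $K$ and set $\theta=5W/v=40KL^2$. Suppose that $[s_1,s_2]$ contains a regular time and has length at least $\theta$. Then $Y_{s_2}-Y_{s_1}\geq\frac45v(s_2-s_1)\geq4W$. By Lemma~\ref{lem:basic} and $g\leq AL^{d-4}$,
\begin{equation}\label{eq:far}
g\,G(X_{s_2}-X_{s_1})\leq C_0L^{-2}e^{-c_0(s_2-s_1)/L^2}.
\end{equation}

\subsection{Calm blocks}

We now control the interactions at short distances. Consider the set of paths
\[
\mathcal D=\{R>W'\}\cup\{\Delta_1>3W,\ \Delta\notin D\}
\]
and, for a constant $\varepsilon_1>0$, the functional
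\[
f_*=\varepsilon_1L^{-2}\bigl(g\,G(\Delta)+g^2\,T\,G(\Delta)^2\bigr)+10\,\theta^{-2}\,\one_{\mathcal D}.
\]
A \emph{block} is an interval $[5j\theta,5(j+1)\theta]\subset[0,T]$, with $j\in\Z$. It is \emph{calm} if $\iint f_*(\omega[s,u])\,\dd s\,\dd u\leq1$, where the integral is over $s<u$ in the block. Let $T_{\rm nc}$ be the total length of the blocks that are not calm.

\begin{lemma}\label{lem:calm}
One can choose $\varepsilon_1$, $K'>K$ and $\varepsilon_0$ so that $\nr{e^{T_{\rm nc}/L^2}}_t\leq CL^2$.
\end{lemma}

\begin{proof}
Expanding the product over the blocks,
\[
e^{T_{\rm nc}/L^2}\leq\prod_{\text{blocks}}\Bigl(1+e^{5\theta/L^2}\iint f_*\Bigr)\leq\sum_{j\geq0}e^{5j\theta/L^2}\,(1*f_*)^{*j}*1 .
\]
So it is enough to ensure that $e^{5\theta/L^2}\chi_t\nr{f_*}_t\leq\frac12$. For this, we show that $L^2\nr{f_*}_t$ can be made smaller than any given constant.

Use~\eqref{eq:bubble} for $|x|<L$ and Lemma~\ref{lem:basic} for $|x|\geq L$. This gives
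\[
\nr{gG(\Delta)}_t\leq g\sum_xG(x)^2e^{tx_1}\leq CgB+CgL^{2-d}\chi_t\leq C .
\]
Since $T=1*1$ and $G*G\leq B$, we also have
\[
\nr{g^2TG(\Delta)^2}_t\leq g^2\sum_x(G*G)(x)\,G(x)^2e^{tx_1}\leq C .
\]
The first term of $f_*$ is thus handled by taking $\varepsilon_1$ small.

For the second term, let $T_0>0$. By~\eqref{eq:time} and~\eqref{eq:mu},
\begin{equation}\label{eq:exit}
\varrho:=\nr{\IF{T>T_0\text{ or }R>W'}}_t\leq\chi_t^2/T_0+CL^2e^{\mu T_0-4K'}.
\end{equation}
The paths with $T\leq T_0$ and $R\leq W'$ contribute at most $e^{\mu T_0}b(x)$ to $G(x)$. By Lemma~\ref{lem:norm} and the definition of $D$,
\[
\nr{\one_{\mathcal D}}_t\leq\varrho+\sum_{x\notin D,\ x_1>3W}G(x)e^{tx_1}\leq2\varrho+\varepsilon_0L^{2-d}(2W'+1)^de^{\mu T_0+2K'}.
\]
This is an arbitrarily small multiple of $L^2$ if we take $T_0/L^2$ large, then $K'$ large, and finally $\varepsilon_0$ small.
\end{proof}

We fix these constants. A block is \emph{good} if it is calm and its irregular times have measure at most $\theta/10$. For $s$ in the second or fourth fifth of a good block, let
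\[
V(s)=g\int_{s-\theta}^{s+\theta}G(X_u-X_s)\,\dd u+g^2\int_{s-\theta}^s\int_s^{s+\theta}G(X_{s_2}-X_{s_1})^2\,\dd s_2\,\dd s_1 .
\]
Since the block is calm, the integral of $V$ over these two fifths is at most $2L^2/\varepsilon_1$. So $V>20/\varepsilon_1$ on a set of measure at most $\theta/10$.

A pair $(\sigma,\tau)$, with $\sigma$ in the second fifth and $\tau$ in the fourth, is \emph{suitable} if both times are regular, both satisfy $V\leq20/\varepsilon_1$, and $\omega[\sigma,\tau]\notin\mathcal D$. In a good block, the suitable pairs have measure at least
\begin{equation}\label{eq:suitable}
(4\theta/5)^2-\theta^2/10\geq\theta^2/2 .
\end{equation}
Let $(\sigma,\tau)$ be suitable and let $s\in\{\sigma,\tau\}$. By~\eqref{eq:far},
\[
g\int_0^TG(X_u-X_s)\,\dd u\leq N:=20/\varepsilon_1+2C_0/c_0 ,
\]
which fixes our last constant. By~\eqref{eq:J} and~\eqref{eq:far}, the sticks containing $s$ have total intensity at most $C$. Moreover, a suitable pair satisfies (C2). It also satisfies (C1) if the mark $u$ preceding $\sigma$ has color $1$ and $\sigma-u\geq\theta':=4W'/v$.

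\subsection{Abundance of cuts}

A path is \emph{typical} if $T_{\rm irr}\leq T/500$ and $T_{\rm nc}\leq T/10$. A cut is \emph{central} if $\sigma$ and $\tau$ are regular and belong to $[T/10,9T/10]$.

\begin{lemma}\label{lem:nocut}
Given a typical path $\omega$, the probability that there is no central cut is at most $Ce^{-c_1T/L^2}$. The probability that $\eta\omega\eta'$ has no cut is at most $C_{\eta,\eta'}e^{-c_1T/L^2}$. Here, $c_1>0$ depends only on $A$.
\end{lemma}

\begin{proof}
We may assume that $T/L^2$ is larger than any given constant. The blocks that are not good have total length at most $50T_{\rm irr}+T_{\rm nc}\leq T/5$. So the good blocks contained in $[T/10,9T/10]$ have total length at least $T/2$.

Let $\theta''\geq5\theta+2\theta'$, and call a stick \emph{long} if its length exceeds $\theta''$, and \emph{short} otherwise. Let $\Sigma$ be the sum of the lengths of the long sticks that contain a regular time. By~\eqref{eq:J} and~\eqref{eq:far}, if $\theta''/L^2$ is a large enough constant,
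\[
\log\mathbb E\bigl[e^{c_0\Sigma/L^2}\bigr]\leq T\int_{\theta''}^\infty2C_0^2L^{-4}e^{-c_0l/L^2}\,\dd l\leq\frac{c_0T}{24L^2}.
\]
Hence $\Sigma\leq T/12$, except with probability $e^{-c_0T/(24L^2)}$.

Condition on the long sticks and assume that $\Sigma\leq T/12$. A long stick of length $l$ meets blocks of total length at most $3l$. We can thus select at least $cT/L^2$ good blocks in $[T/10,9T/10]$, at mutual distances larger than $2\theta''$, in which no regular time is covered by a long stick.

For each selected block, consider the event that there are consecutive marks $u<\sigma<\tau$, with colors $1,2,3$, such that $(\sigma,\tau)$ is suitable and $\theta'\leq\sigma-u\leq2\theta'$. There is at most one such triple. By~\eqref{eq:suitable}, the event has probability at least
\[
(\mu/3)^3\,\theta'\,(\theta^2/2)\,e^{-\mu(2\theta'+3\theta)}\geq c .
\]
Given the triple, with probability at least $c_*e^{-C}$, no short stick contains $\sigma$ or $\tau$ and the label of $\sigma$ is at most $c_*$. In that case, $(\sigma,\tau)$ is a central cut. These events involve only the marks and the short sticks within distance $\theta''$ of the block, so they are independent for different selected blocks. This proves the first claim.

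For the second one, use the same decorations on $\omega$. If $s\in[T/10,9T/10]$ is regular, then $Y_s-Y_0$ and $Y_T-Y_s$ are at least $vT/10-W$. So, when $T$ is large in terms of $\eta$ and $\eta'$, the boundary pieces do not affect (C1), (C2) and (C4) for a central cut. Consider a stick that has an endpoint in a boundary piece and contains such a time $s$. The positions of the path at its two endpoints are at distance at least $vT/20$. By~\eqref{eq:J} and Lemma~\ref{lem:basic}, these sticks have total intensity at most $C_{\eta,\eta'}Te^{-cT/L^2}$. The claim follows after decreasing $c_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Let $c_2=\min(\epsilon,c_1/(3\mu_0))$ and $\mathcal Z=e^{m\Delta_1+c_2|\Delta|/L}$. We must bound the integral, with respect to $w\,\Q_0$, of $\mathcal Z$ times the probability that there is no cut.

If $R\geq\mu TL$, then $\mathcal Z\leq e^{3R/L}\leq e^{4R/L-\mu T}$. By~\eqref{eq:mu}, these paths contribute at most $CL^2$. The remaining paths satisfy $|\Delta|\leq\mu_0T/L$, and therefore
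\[
\mathcal Z\leq e^{t\Delta_1+T/(4000L^2)}\qquad\text{and}\qquad\mathcal Z\leq e^{(1-c_2)m\Delta_1+c_1T/L^2}.
\]
If the path is not typical, then $e^{T/(4000L^2)}\leq e^{T_{\rm irr}/(8L^2)}+e^{T_{\rm nc}/L^2}$. By the first bound and Lemmas~\ref{lem:regular} and~\ref{lem:calm}, such paths contribute at most $CL^2$. By the second bound and Lemma~\ref{lem:nocut}, the typical paths contribute at most $C\chi_{(1-c_2)m}\leq CL^2$. In view of~\eqref{eq:etabound}, the same proof applies to $I^{\eta,\eta'}$.
\end{proof}

\section{Upper gap on the lattice}\label{sec:spec}

In this section, we complete the proof of Theorem~\ref{thm:lattice}. For a function $f$ on $\Zd$, we write $\hat f(t,k)=\sum_{r,y}e^{tr-ik\cdot y}f(r,y)$, where $t$ is now a complex variable.

\subsection{Zeros of the renewal equation}

Since $q\leq CL^{-4}G$ and $q$ is supported in $\{|x|\leq W'\}$, Proposition~\ref{prop:gap} shows that the transforms of $I$, $I_{\rm in}$, $I_{\rm out}$, $I_{\rm io}$, $q$ and $p$ are analytic in a complex polydisc $\{|t-m|<c/L,\ |k|<c/L\}$. There, the first four are bounded by $CL^2$, while $|\hat q|\leq CL^{-2}$ and $|\hat p|\leq C$. Recall that $\chi_t$ is finite for $t<m$ and infinite for $t>m$. By~\eqref{eq:renewal}, this forces
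\[
\hat p(m,0)=1 .
\]
For $0<\operatorname{Re}t<m$ and real $k$, we then have $|\hat p|<1$, and
\begin{equation}\label{eq:OZ}
\hat G^{\eta,\eta'}=\hat I^{\eta,\eta'}+\frac{\hat I_{\rm out}^{\eta,\varnothing}\;\hat q\;\hat I_{\rm in}^{\varnothing,\eta'}}{1-\hat p}.
\end{equation}
For every real $k$, the right-hand side is meromorphic in $\{|t-m|<c/L\}$.

\begin{lemma}\label{lem:zeros}
There exist $0<\delta<\kappa<1$, depending only on $A$, such that the disc $\{|t-m|\leq\kappa m\}$ lies in the above domain and the following holds for real $k$.
\begin{enumerate}[label=\alph*)]
\item If $|k|\leq\kappa m$, then $1-\hat p(\cdot,k)$ has a unique zero $E(k)$ in this disc. It is simple and belongs to $[m,(1+\kappa/2)m]$. The function $E$ has the analytic extension stated in Theorem~\ref{thm:lattice}, and $|\hat I_{\rm out}\hat q\hat I_{\rm in}/\partial_t\hat p|\geq cL$ at $(E(k),k)$.
\item If $\kappa m\leq|k|\leq\delta$, then $|\hat p(t,k)|<1$ for $t\in[m,(1+\delta)m]$.
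\end{enumerate}
\end{lemma}

\begin{proof}
a) Because of the support of $p$, we have $\partial_t\hat p(m,0)\geq L$. In the variables $L(t-m)$ and $Lk$, the function $\hat p$ is thus bounded on a fixed polydisc, and its derivative in the first variable at the origin is at least $1$. By Cauchy's estimates and Rouch\'e's theorem, there is a smaller fixed polydisc in which the zeros of $1-\hat p$ are simple and form the graph of an analytic function $E$, with $E(0)=m$ and $|E|\leq2m$.

By symmetry, $\hat p$ is even in $k$, and real for real arguments. So the same is true of $E$, and $|E(k)-m|\leq CL|k|^2$. For real $k$, we have $E(k)\geq m$, since $|\hat p(t,k)|<1$ for $t<m$. Finally, at $(m,0)$,
\[
\hat I_{\rm out}\,\hat q\,\hat I_{\rm in}\geq\hat I_{\rm io}^2\,\hat q=1/\hat q\geq cL^2 .
\]
By Cauchy's estimates, such a bound persists on a fixed neighborhood, where $|\partial_t\hat p|\leq CL$. Since $c\leq mL\leq2$, the claim holds for any small enough $\kappa$.

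b) Let $t\in[m,(1+\kappa)m]$. We have $\hat q(t,0)\geq1/\hat I_{\rm io}(m,0)\geq cL^{-2}$, and $q\leq CL^{-2-d}$ by Lemma~\ref{lem:basic}. So the probability measure $q(x)e^{tx_1}/\hat q(t,0)$ is supported in $\{|x|\leq W'\}$ and gives mass at most $CL^{-d}$ to each point.

Let $\kappa m\leq|k|\leq\delta_1$. Counting along the lines parallel to the largest component of $k$, we see that the proportion of points $(r,y)$ of this box for which $k\cdot y$ is within $\delta_1$ of a given value modulo $2\pi$ is at most $C\delta_1/\kappa$. If $\delta_1$ is a small enough constant, these points have probability at most $1/2$. Hence $|\hat q(t,k)|\leq(1-c\delta_1^2)\,\hat q(t,0)$, and
\[
|\hat p(t,k)|\leq(1-c\delta_1^2)\,\hat p(t,0)\leq(1-c\delta_1^2)\bigl(1+CL(t-m)\bigr).
\]
It remains to take $\delta$ small compared with $\delta_1^2$.
\end{proof}

\subsection{States created by one walk}

Fix $k$ as in case a) or b) of Lemma~\ref{lem:zeros}. Let $\Pi$ be the spectral projection of $H$ on $\HH_k$ for the interval $[0,(1+\kappa)m)$ in case a), and for $[0,(1+\delta)m)$ in case b). Let $\mathcal K\subset\HH_k$ be the closed span of the vectors $\Psi=\vp_xe^{-h\cdot\vp^2/2}$, where $x_1\geq0$ and $h$ is supported in $\{x_1\geq1\}$.

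\begin{lemma}\label{lem:onewalk}
In case a), $\Pi\vp_0$ is an eigenvector of $H$ with eigenvalue $E(k)$ and squared norm at least $cL$, and it spans $\Pi\mathcal K$. In case b), $\Pi\mathcal K=\{0\}$.
\end{lemma}

\begin{proof}
Let $\Psi,\Psi'$ correspond to $(x,h)$ and $(x',h')$. Choose $\eta$ and $\eta'$ so that the local times of $\vartheta x+\eta$ and $x'+\eta'$ are $\vartheta h/(2g)$ and $h'/(2g)$. If $z_1\geq0$, the supports of $\vartheta h$ and $\tr_zh'$ are disjoint, and~\eqref{eq:chain} and~\eqref{eq:BFS} give
\[
\ev{\vartheta\Psi\;\tr_z\Psi'}=C_hC_{h'}\,G^{\eta,\eta'}(z+x'-\vartheta x),
\]
where $C_h>0$ depends on $h$ but not on $z$. Since $G^{\eta,\eta'}$ is summable, the terms with $z_1<0$ contribute to its transform a function that is analytic in $\{\operatorname{Re}t>0\}$. Let $\rho$ be the spectral measure of $H$ associated with $\Psi$ and $\Psi'$. We deduce from~\eqref{eq:OZ} that
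\[
\sum_{r\geq0}e^{tr}(\Psi,e^{-rH}\Psi')_k=\int\frac{\rho(\dd E)}{1-e^{t-E}}
\]
converges for $\operatorname{Re}t<m$ and extends meromorphically to $\{|t-m|<\kappa m\}$, with poles only at the zeros of $1-\hat p$.

Take first $\Psi'=\Psi$. The convergence shows that $\rho$ does not charge $[0,m)$. By the Stieltjes inversion formula, its restriction to $[m,(1+\kappa)m)$ is carried by the zeros of $1-\hat p$. This proves case b). In case a), it shows that $H\Pi\Psi=E(k)\Pi\Psi$. Taking residues, we then obtain
\[
(\Pi\Psi,\Pi\Psi')_k=C_hC_{h'}\,e^{-\zeta\cdot(x'-\vartheta x)}\;\frac{\hat I_{\rm out}^{\eta,\varnothing}\,\hat q\,\hat I_{\rm in}^{\varnothing,\eta'}}{\partial_t\hat p}\bigl(E(k),k\bigr),\qquad\zeta=(E(k),-ik).
\]
This is the product of a function of $\Psi$ and a function of $\Psi'$, so $\Pi\mathcal K$ has dimension at most one. For $\Psi=\Psi'=\vp_0$, it is at least $cL$ by Lemma~\ref{lem:zeros}.
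\end{proof}

\subsection{General states}

In this subsection, $C_F$ may depend on $F$ and on all the parameters of the model. By~\eqref{eq:spectral},
\begin{equation}\label{eq:plane}
\sum_yG(r,y)\leq\chi e^{-m|r|}.
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $F=\vp_{z_0}\cdots\vp_{z_{2n}}e^{-h\cdot\vp^2/2}$ depend on the spins in $\{x_1\geq0\}$. For $r\geq1$, the distance in $\HH_k$ from $e^{-rH}F$ to $\mathcal K$ is at most $C_Fe^{-2mr}$.
\end{lemma}

\begin{proof}
Let $F_r=\tr_{re_1}F$, $z_i^r=z_i+re_1$ and $h_r=\tr_{re_1}h$. For an integer $j$, define
\[
\Psi_j=\sum_i\ \sum_{\text{pairings}}\ \int\prod\Q(\dd\omega)\;e^{-g\ell\cdot\ell-(\nu+h_r)\cdot\ell}\;\vp_{z_i^r}\,e^{-(h_r+2g\ell)\cdot\vp^2/2}.
\]
The second sum is over the pairings of the $2n$ points other than $z_i^r$, the integral is over $n$ walks realizing the pairing, and $\ell$ is their total local time. The walks are required to be \emph{confined}: they stay in $\{x_1\geq1,\ |x|\leq j\}$ and have duration at most $j$. The integrand is bounded and continuous in $\ell$, so $\Psi_j\in\mathcal K$.

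Fix $y\in\Z^{d-1}$. By~\eqref{eq:BFS}, $\ev{\vartheta F_r\;\tr_{(0,y)}F_r}$ is the total weight of the systems of walks that pair the $2n+1$ left points and the $2n+1$ right points. Here the weight is $\ev{e^{-\bar h\cdot\vp^2/2}}\,w^{\bar h}$, with $\bar h=\vartheta h_r+\tr_{(0,y)}h_r$. Let $\mathcal L$ be the set of systems in which $n$ walks join left points and are reflections of confined walks. Define $\mathcal R$ similarly on the right.

By~\eqref{eq:chain}, replacing the left factor $F_r$ by $\Psi_j$ restricts the integral to $\mathcal L$, and replacing the right factor restricts it to $\mathcal R$. Replacing both restricts it to $\mathcal L\cap\mathcal R$, because the left and right confined walks lie in disjoint half-spaces. By inclusion-exclusion,
\[
\ev{\vartheta(F_r-\Psi_j)\;\tr_{(0,y)}(F_r-\Psi_j)}
\]
is the weight of the systems that belong to neither $\mathcal L$ nor $\mathcal R$.

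Sum over $y$ and let $j\to\infty$. By dominated convergence, $\limsup_j\nr{F_r-\Psi_j}_k^2$ is at most the weight, summed over $y$, of the systems in which either at least three walks go from left to right, or a walk joining two left points visits $\{x_1=0\}$. There is always one walk from left to right. By~\eqref{eq:plane}, it contributes $C_Fe^{-2mr}$ after summation over $y$. A second walk from left to right contributes another factor $C_Fe^{-2mr}$. So does a walk between left points $z,z'$ that visits $\{x_1=0\}$: cutting it at a jump into this hyperplane bounds its contribution by
\[
\sum_{x:\,x_1=0}G(x-e_1-z)\,G(z'-x)\leq C_Fe^{-2mr}.
\]
The total is at most $C_Fe^{-4mr}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
Let $\Pi'$ be the projection on the orthogonal complement of $\Pi\mathcal K$ in the range of $\Pi$. It vanishes on $\mathcal K$ and, by Lemma~\ref{lem:onewalk}, it commutes with $H$. For $F$ as in Lemma~\ref{lem:reduction},
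\[
e^{-(1+\kappa)mr}\nr{\Pi'F}_k\leq\nr{\Pi'e^{-rH}F}_k\leq C_Fe^{-2mr}.
\]
Letting $r\to\infty$ gives $\Pi'F=0$. These vectors span a dense subspace, so the range of $\Pi$ is $\Pi\mathcal K$. Items~(ii) and~(iii) now follow from Lemmas~\ref{lem:zeros} and~\ref{lem:onewalk}.
\end{proof}

\section{Continuum limit}\label{sec:cont}

\subsection{Proof of Theorem~\ref{thm:main}}

Since $g\chi^{(4-d)/2}=\lambda(a^2\chi)^{(4-d)/2}$, Theorem~\ref{thm:lattice} applies for all small $a$, with the same constants. Along a further subsequence, $m/a\to M\in(0,\infty)$. By Montel's theorem, we may also assume that $E(ak)/a$ converges on $\{|k|<2\kappa M\}$ to an analytic function $\EE(k)$. Let
\[
U=\{k\in\R^{d-1}:\ |k|<\kappa M,\ \EE(k)<(1+\delta)M\}.
\]

We first recall the argument of~\cite{Feldman,Spencer} in our setting. Let $F$ be a lattice monomial in the spins of $\{x_1\geq0\}$. If $F$ is odd, the Gaussian inequality and~\eqref{eq:plane} give $\ev{\vartheta F\,\tr_{re_1}F}\leq C_Fe^{-mr}$. If $F$ is even, the systems of walks without crossing contribute at most $\ev F^2$, by~\eqref{eq:chain} and Griffiths' inequality. The other systems have at least two crossings, so that $\ev{\vartheta F;\tr_{re_1}F}\leq C_Fe^{-2mr}$. By the spectral theorem, every odd polynomial $F$ thus satisfies
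\[
\ev{\overline{\vartheta F};\tr_{re_1}F}\leq e^{-mr}\ev{\overline{\vartheta F}\,F},
\]
and every even one satisfies the same bound with $2m$ in place of $m$. These inequalities pass to the limit. They prove~(i), and they show that $\HH_1$ lies in the odd subspace.

Let now $F,F'$ be odd polynomials in the continuum field, supported in $\{x_1>0\}$, and let $F_a,F'_a$ be their lattice versions. For $r\geq0$ and $k\in\R^{d-1}$, set
\[
\Gamma_{F,F'}(r,k)=\int e^{-ik\cdot y}(F,e^{-rH+iy\cdot P}F')\,\dd y .
\]
By~\eqref{eq:chit}, $\sum_xG(x)e^{c|x|/L}\leq CL^2$. Together with the Gaussian inequality, this shows that the correlations between $\vartheta F_a$ and the translates of $F'_a$ are equicontinuous and decay exponentially, uniformly in $a$. By dominated convergence,
\[
\Gamma_{F,F'}(r,k)=\lim_{a\downarrow0}a^{d-1}\bigl(F_a,e^{-\lfloor r/a\rfloor H}F'_a\bigr)_{ak},
\]
where the right-hand side refers to the lattice model.

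Apply Theorem~\ref{thm:lattice}, and note that $a^{d-1}\nr{F_a}_{ak}^2$ is bounded. For $|k|>\kappa M$, we get $|\Gamma_{F,F'}(r,k)|\leq C_{F,F'}e^{-(1+\delta)Mr}$. For $|k|<\kappa M$, we get
\begin{equation}\label{eq:Xi}
\bigl|\Gamma_{F,F'}(r,k)-\Xi_{F,F'}(k)\,e^{-r\EE(k)}\bigr|\leq C_{F,F'}\,e^{-(1+\kappa)Mr},
\end{equation}
where $\Xi_{F,F'}(k)$ is any limit point of $a^{d-1}(\Pi F_a,\Pi F'_a)_{ak}$. As $\EE\leq(1+\kappa/2)M$, the bound~\eqref{eq:Xi} shows that this limit point is unique, and continuous in $k$. The form $\Xi(k)$ is nonnegative and has rank at most one.

Let $F_0=\Phi(f)$, where $f\geq0$ is nonzero and supported in $\{x_1>0,\ |x|\leq1/(2M)\}$. In the lattice space $\HH_k$, we have $\vp_{(r,y)}=e^{ik\cdot y}e^{-rH}\vp_0$. The lower bound on $\nr{\Pi\vp_0}^2$ therefore gives, for $|k|<\kappa M$,
\[
\Xi_{F_0,F_0}(k)\geq c\,\liminf_{a\downarrow0}(aL)\,\Bigl|\int f(r,y)\,e^{-r\EE(k)+ik\cdot y}\,\dd r\,\dd y\Bigr|^2>0 .
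\]

The joint spectral measure of $(H,P)$ in the state $F$ has the form $\rho_k(\dd E)\,\dd k/(2\pi)^{d-1}$, where the Laplace transform of the positive measure $\rho_k$ is $\Gamma_{F,F}(\cdot,k)$. By the above bounds, for almost every $k$, the restriction of $\rho_k$ to $[0,(1+\delta)M)$ is an atom of mass $\Xi_{F,F}(k)$ at $\EE(k)$ if $k\in U$, and it vanishes otherwise. Hence $H=\EE(P)$ on $\HH_1$. Since $\Xi$ has rank one, sending the projection of $F$ on $\HH_1$ to the function
\[
k\mapsto(2\pi)^{-(d-1)/2}\,\Xi_{F_0,F}(k)\big/\sqrt{\Xi_{F_0,F_0}(k)}
\]
defines an isometry from $\HH_1$ into $L^2(U)$, which turns $P$ into multiplication by $k$. The image of $F_0$ vanishes nowhere. So the images of its transverse translates span a dense subspace of $L^2(U)$. This proves~(ii) and~(iii).\qed

\subsection{Proof of Corollary~\ref{cor:main}}

A Euclidean invariant limit satisfies the axioms of~\cite{OS}, the growth condition being a consequence of the Gaussian inequality. The Lorentz transformations are then unitarily implemented. A point of the spectrum with mass $M'\in(0,(1+\delta)M)$ can be boosted to $(M',0)$, so $M'=\EE(0)=M$. A nonzero point with mass zero could be boosted to an energy smaller than $M$, which is excluded. The boosts of the graph of $\EE$ cover the shell of mass $M$, which therefore has multiplicity one.

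It remains to identify the limit when $d=2$. Let $f_1,\dots,f_{2n}\geq0$ be test functions. Let $\Lambda$ contain all the lattice points within distance $rL$ of their rescaled supports. The weight of a system of walks inside $\Lambda$ is at least as large in the finite-volume model as in the infinite-volume one. Hence, arguing as in~\eqref{eq:exit},
\[
0\leq\Bigl\langle\prod_i\Phi_a(f_i)\Bigr\rangle-\Bigl\langle\prod_i\Phi_a(f_i)\Bigr\rangle_\Lambda\leq C_fL^{-2}\nr{\IF{R>rL}}\leq C_f\Bigl(\frac{L^2}{T_0}+Ce^{\mu T_0-6r}\Bigr).
\]
With $T_0=r/\mu$, this tends to zero as $r\to\infty$, uniformly in $a$. So the continuum limit and the infinite-volume limit commute. With Wick ordering, taking first $a\downarrow0$ in a square and then letting the square grow produces the half-Dirichlet $\vp^4_2$ field, which is Euclidean invariant; see~\cite{GRS} and~\cite[Chapter~VIII]{Simon}.\qed

\appendix

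\section{Basic results on the lattice $\vp^4$ model}\label{app}

We list the classical facts used above, assuming that $\chi<\infty$. General references are~\cite{GJ,FFS} and~\cite[Section~5]{ADC}.

\subsection{Correlation inequalities}

Griffiths' inequalities state that expectations and covariances of monomials in $\vp$ are nonnegative. So the expectation of a monomial is nondecreasing in $\Lambda$, and nonincreasing in $\nu$ and in $h$. The Messager--Miracle-Sol\'e inequalities imply that
\begin{equation}\label{eq:MMS}
G(x)\leq G(y)\qquad\text{whenever }\nr y_1\leq|x| .
\end{equation}
We use the Aizenman--Graham inequality~\cite{AG} (see also~\cite[Chapter~12]{FFS}) in the form
\begin{equation}\label{eq:AG}
\ev{\vp_x\vp_y;\vp_z^2}\geq2G(x-z)G(z-y)-3g\sum_{z'}\ev{\vp_x\vp_y;\vp_{z'}^2}\,G(z'-z)^2 .
\end{equation}
The value of the numerical constant plays no role. For an Ising ferromagnet with couplings $J_{ij}$, the inequality bounds the fourth Ursell function by
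\begin{multline*}
|U_4(x,y,z,z')|\leq\sum_{i,j}J_{ij}\ev{\sigma_x\sigma_y;\sigma_i\sigma_j}\ev{\sigma_j\sigma_z}\ev{\sigma_j\sigma_{z'}}\\
+\ev{\sigma_x\sigma_y}\bigl(\ev{\sigma_x\sigma_z}\ev{\sigma_x\sigma_{z'}}+\ev{\sigma_y\sigma_z}\ev{\sigma_y\sigma_{z'}}\bigr).
\end{multline*}
To pass to~\eqref{eq:AG}, one writes $\vp_x$ as the limit of $(3g)^{-1/4}n^{-3/4}\sum_{i\leq n}\sigma_{x,i}$, with couplings $(1+o(1))/n$ inside a block and $O(n^{-3/2})$ between neighboring blocks~\cite{SG}. The pairs $i,j$ in the same block produce the last term of~\eqref{eq:AG}, and all the other terms are $O(n^{-1/2})$.

\subsection{The representation in infinite volume}

Formula~\eqref{eq:BFS} is proved in~\cite{BFSp,Dynkin} in finite volume, with walks restricted to $\Lambda$ and with $\ev\cdot_\Lambda$ in the weight. The proof of~\eqref{eq:time} applies there, and shows that the walks with duration larger than $T_0$ contribute $O(1/T_0)$, uniformly in $\Lambda$. For the other walks, the weights are bounded and converge. This gives~\eqref{eq:BFS} on $\Zd$.

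\subsection{Reflection positivity}

The state $\ev\cdot$ is reflection positive for the hyperplanes $\{x_1=0\}$ and $\{x_1=\frac12\}$. For every local observable $F$ in $\{x_1\geq0\}$, there is therefore a positive measure $\rho_F$ on $[0,\infty]\times[-\pi,\pi]^{d-1}$ such that
\[
\ev{\overline{\vartheta F}\;\tr_{(r,y)}F}=\int e^{-rE+ik\cdot y}\,\rho_F(\dd E,\dd k),\qquad r\geq0 .
\]
For the odd functions in~\eqref{eq:fiber}, the left-hand side is summable in $y$, by the Gaussian inequality. Then $(F,\tr_{re_1}F)_k$ is continuous in $k$ and is proportional to the density of $\int e^{-rE}\rho_F(\dd E,\cdot)$. Hence $0\leq(F,\tr_{e_1}F)_k\leq(F,F)_k$ for every $k$, which justifies the definition of $\HH_k$ and $H$. For $F=\vp_0$ and $k=0$, the spectral theorem gives
\begin{equation}\label{eq:spectral}
\sum_yG(r,y)=\int_{[m,\infty]}e^{-E|r|}\,\rho(\dd E)
\end{equation}
for a positive measure $\rho$. Finally, the infrared bound~\cite{FSS} states that, for $\xi\in[-\pi,\pi]^d$,
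\[
0\leq\sum_xe^{i\xi\cdot x}G(x)\leq\Bigl(\sum_{j=1}^d2(1-\cos\xi_j)\Bigr)^{-1}.
\]

\end{document}
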